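\documentclass{amsart}
\usepackage{hyperref,enumerate,amssymb,esint}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Subelliptic Harmonic Maps into Spheres]{Existence and Regularity of Subelliptic Harmonic Maps into Spheres in Dimensions Three and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed contact metric manifold of dimension three or five, and in particular every such pseudohermitian CR manifold, admits infinitely many smooth nonconstant subelliptic harmonic maps into round spheres. Their energy densities maximize the normalized weighted eigenvalues of the sub-Laplacian. We also show that stable subelliptic harmonic maps into $\Sp^N$, which include energy minimizers, have no singular points in dimension three if $N\ge4$, and in dimension five if $N$ is large. This regularity fails in dimensions nine and higher. Both theorems rest on a Liouville theorem on the Heisenberg group, proved without a monotonicity formula.
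\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Introduction}

Let $M$ be a connected manifold of dimension $2m+1$ with a contact form $\theta$, and let $J$ be a complex structure on $H=\ker\theta$ for which $g=\frac14d\theta(\cdot,J\cdot)$ is a metric on $H$. We call $(M,\theta,J)$ a \textit{contact metric manifold}. This class contains all strictly pseudoconvex pseudohermitian CR manifolds and, for $m=1$, all sub-Riemannian metrics on co-oriented contact structures. Integrals are taken with respect to a fixed multiple of $\theta\wedge(d\theta)^m$. We write $\nabla$ for the horizontal gradient, $\Delta_b=\Div\nabla$ for the \textit{sub-Laplacian}, and $S^{1,2}$ for the space of $L^2$ functions with $\nabla f\in L^2$. The model is the Heisenberg group $\HH^m=\mathbb{C}^m\times\mathbb{R}$, with coordinates $(z,t)$, $z=x+iy$, Lebesgue measure, and orthonormal horizontal frame
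\[
X_j=\partial_{x_j}+2y_j\partial_t,\qquad Y_j=\partial_{y_j}-2x_j\partial_t .
\]
Its homogeneous dimension is $Q=2m+2$.

A map $u\in S^{1,2}_{loc}(M,\Sp^N)$ is \textit{subelliptic harmonic}, or \textit{pseudoharmonic}, if it is a critical point of the energy $\int|\nabla u|^2$, that is, a weak solution of
\begin{equation}\label{HM}
-\Delta_bu=|\nabla u|^2u .
\end{equation}
By a \textit{test function} we mean a compactly supported element of $S^{1,2}\cap L^\infty$. For a potential $V$ we set
\begin{equation}
I_V(\xi):=\int|\nabla\xi|^2-V|\xi|^2 .
\end{equation}
A solution of \eqref{HM} is \textit{stable} if $I_{|\nabla u|^2}(\xi)\ge0$ for all $\mathbb{R}^{N+1}$-valued test functions with $\xi\cdot u=0$. This quantity is the second variation of the energy along $(u+s\xi)/|u+s\xi|$, so energy minimizers are stable.

These maps were introduced by Jost and Xu \cite{JostXu} and, on CR manifolds, by Barletta, Dragomir and Urakawa \cite{BDU}. Smooth solutions have been constructed for the Dirichlet problem with image in a convex ball \cite{JostXu}, and for targets of nonpositive curvature \cite{ChangChang,RenYang,Dong}. For spheres, two basic questions have, to our knowledge, remained open in every dimension.
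\begin{enumerate}[(i)]
\item Does every closed $M$ admit a smooth nonconstant subelliptic harmonic map into some sphere? Minimization does not help, since such maps are unstable when $N\ge3$ \cite{CDY}.
\item Are energy minimizing maps into spheres of high dimension smooth? Haj\l asz and Strzelecki \cite{HS} proved continuity of sphere-valued critical points of the scale-invariant energy $\int|\nabla u|^Q$. For the quadratic energy, which is supercritical because $Q\ge4$, Wang \cite{Wang} obtained $\epsilon$-regularity and partial regularity results on Carnot groups.
\end{enumerate}

We recall what is known for Riemannian domains. Question (ii) was answered in low dimensions by Schoen and Uhlenbeck \cite{SU}. Their result was extended by Lin and Wang \cite{LinWang}, and X. Li \cite{Li} recently found the optimal dimensions. Karpukhin and Stern \cite{KS} answered (i) in dimensions $3$ to $5$, and showed that for large targets their maps solve a maximization problem for the first weighted eigenvalue. Vinokurov \cite{Vinokurov} treated all eigenvalues, and obtained smooth maps up to dimension $6$. The regularity theory in these works relies on the monotonicity formula, which reduces matters to homogeneous maps. The proof of that formula does not carry over to $\HH^m$, because the generator of the dilations is not horizontal. We therefore have to rule out blow-up limits that have no symmetry.

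\subsection{Statement of Results}

Let $M$ be closed. For $0\le\beta\in L^1(M)$ with $\beta\not\equiv0$, and $k\ge1$, define
\begin{equation}
\lambda_k(\beta):=\inf_{F}\sup_{f\in F\setminus\{0\}}\frac{\int_M|\nabla f|^2}{\int_M\beta f^2},\qquad F_k(\beta):=\lambda_k(\beta)\int_M\beta ,
\end{equation}
where $F\subset C^\infty(M)$ ranges over subspaces of dimension $k+1$, and the quotient is $+\infty$ if its denominator vanishes. For $V\in L^\infty(M)$ of any sign, let $\ind V$ be the number of negative eigenvalues of $-\Delta_b-V$, and set
\begin{equation}
\V_k:=\sup\left\{\int_MV:\ V\in L^\infty(M),\ \ind V\le k\right\}.
\end{equation}

\begin{theorem}\label{Existence}
Let $M$ be a closed contact metric manifold of dimension $3$ or $5$. For every $k\ge1$ there are an integer $N$ and a smooth nonconstant subelliptic harmonic map $u_k:M\to\Sp^N$ such that
\[
\lambda_k(|\nabla u_k|^2)=1,\qquad \int_M|\nabla u_k|^2=\V_k=\max_\beta F_k(\beta).
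\]
\end{theorem}

Since $\V_k\ge F_k(1)\to\infty$, this answers (i) in these dimensions.

\begin{corollary}
Every closed contact metric manifold of dimension $3$ or $5$ admits smooth subelliptic harmonic maps into round spheres with arbitrarily large energy.
\end{corollary}

The next result answers (ii) in the same dimensions. It is local, and it assumes neither stationarity nor any restriction on the image.

\begin{theorem}\label{Regularity}
There is an absolute constant $N_0$ with the following property. Let $M$ be a contact metric manifold of dimension $2m+1$, not necessarily compact, and assume that
\begin{equation}\label{Range}
m=1\text{ and }N\ge4,\qquad\text{or}\qquad m=2\text{ and }N\ge N_0 .
\end{equation}
Then every stable subelliptic harmonic map $u:M\to\Sp^N$ is smooth. In particular, every energy minimizing map is smooth.
\end{theorem}

\begin{theorem}\label{Liouville}
If \eqref{Range} holds, then every stable subelliptic harmonic map $\HH^m\to\Sp^N$ is constant. If $m\ge4$ and $N\ge2m-1$, then $(z,t)\mapsto z/|z|\in\Sp^{2m-1}\subseteq\Sp^N$ is a discontinuous energy minimizing map on $\HH^m$.
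\end{theorem}

Thus, for large $N$, seven is the only dimension in which we do not decide (ii). We also do not treat $N\le3$ in dimension three, do not compute $N_0$, and do not address (i) in dimensions seven and higher.

The main new ingredient is Proposition \ref{KeyInequality}. For homogeneous maps on $\mathbb{R}^n$, Li \cite{Li} tests the second variation with a conformal field of the target, corrected by a Killing field built from the mean of the map. We let this correction vary with the radius, and choose it by solving a first order equation involving the spherical means of $u$. The radial variation of these means then appears with a favorable sign, and homogeneity is no longer needed. We combine the resulting inequality with a Hardy inequality for functions of zero spherical mean. The constants match exactly in dimension five, and in dimension three for $N=4$. In these borderline cases the constraint $|u|=1$ supplies the missing gain.

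The existence proof follows a scheme used for other eigenvalue problems in \cite{KNPP,Gursky,PerezAyala}: solve a regularized problem, obtain an identity for a sum of squares of eigenfunctions, and prove estimates that do not depend on the regularization. We regularize by bounding the potential, as in \cite{GNS,KNPP}.

\subsection{Plan of the paper} Section \ref{Preliminaries} collects local estimates and proves the Hardy inequality. Section \ref{SecondVariation} derives the form of stability that we use, and Section \ref{Entire} applies it to solutions on $\HH^m$. Theorems \ref{Regularity} and \ref{Liouville} are proved in Section \ref{StableMaps}. The proof of Theorem \ref{Existence} occupies Sections \ref{Regularized}, \ref{Uniform} and \ref{Removing}.

\section{Preliminaries}\label{Preliminaries}

\noindent{\bf Assumptions and conventions.} The product of horizontal vectors is written $g(\cdot,\cdot)$, and the product in the target is written with a dot. We regard $\mathbb{R}^{N+1}$ as a subspace of $\ell^2$. The Carnot--Carath\'eodory ball is $B_r(x)$, and $f_{B}$ is the mean of $f$ over $B$. We put $2^*=\frac{2Q}{Q-2}$.

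\subsection{Local Estimates}\label{Local}

Take Darboux coordinates centered at $p\in M$. After a linear symplectic change, $g$ is standard at $p$. After the dilation $(z,t)\mapsto(rz,r^2t)$, the operator $r^2\Delta_b$ becomes $\sum Z_i(A^{ij}Z_j)$, where $(Z_i)=(X_j,Y_j)$, and the measure becomes a multiple of Lebesgue measure. As $r\to0$, $A\to\mathrm{Id}$ in $C^\infty_{loc}(\HH^m)$, locally uniformly in $p$. We call this \textit{rescaling at $p$ by $r$}.

Consequently the following standard facts hold for $B_r=B_r(p)$ with constants depending only on $m$, provided $r\le r_0$. Here $r_0>0$ is locally uniform in $p$, and $r_0=\infty$ on $\HH^m$.

\begin{enumerate}
\item[(F1)] $|B_r|$ is comparable to $r^Q$, and $\fint_{B_r}|f-f_{B_r}|^2\le Cr^2\fint_{B_r}|\nabla f|^2$. For $f\in S^{1,2}_0(B_r)$ we have $\|f\|_{2^*}\le C\|\nabla f\|_2$. The embedding $S^{1,2}_{loc}\subset L^2_{loc}$ is compact. See \cite{FS,Jerison}.
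\item[(F2)] If $f\in S^{1,2}(B_r)$ and $\Delta_bf\in L^\infty$, then $\nabla f$ is continuous, the second horizontal derivatives of $f$ are in $L^2_{loc}$, and
\[
\sup_{B_{r/2}}|\nabla f|\le Cr^{-1}\Big(\fint_{B_r}f^2\Big)^{1/2}+Cr\|\Delta_bf\|_\infty .
\]
If also $f\in S_0^{1,2}(B_r)$, then $\|f\|_\infty\le Cr^2\|\Delta_bf\|_\infty$. Weak solutions of $-\Delta_bf=Vf$ with $V$ bounded are locally bounded, and they are smooth where $V$ is. See \cite{FS,RS}.
\item[(F3)] Continuous weak solutions of \eqref{HM} are smooth \cite{XuZuily}.
\end{enumerate}

\subsection{Spherical Means}

On $\HH^m$ we use the coordinates $(\sigma,\phi,\omega)\in\mathbb{R}\times[-\frac\pi2,\frac\pi2]\times\Sp^{2m-1}$ defined by
\[
z=|z|\,\omega,\qquad |z|^2+it=e^{2\sigma+i\phi}.
\]
Then $\rho=e^\sigma$ is the Kor\'anyi norm, and
\begin{equation}\label{Polar}
|\nabla\rho|^2=\cos\phi,\quad \Delta_b\rho=\frac{Q-1}{\rho}|\nabla\rho|^2,\quad dz\,dt=\rho^Q\cos^{m-1}\phi\,d\sigma\,d\phi\,d\omega .
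\end{equation}
A function of $\rho$ is called \textit{radial}. Let $\bar f(\sigma)$ be the mean of $f$ with respect to $\cos^m\phi\,d\phi\,d\omega$, and let $\gamma_m$ be the total mass of this measure. Thus
\begin{equation}\label{Coarea}
\int_{\HH^m}f\,\rho^{-Q}|\nabla\rho|^2=\gamma_m\int_{\mathbb{R}}\bar f\,d\sigma .
\end{equation}
If $\eta$ is smooth and radial, then $\Div(\eta\nabla\rho)$ is $|\nabla\rho|^2$ times a radial function. Integrating by parts, we get
\begin{equation}\label{Mean}
\int\eta\,g(\nabla\rho,\nabla f)=\int\eta\,g(\nabla\rho,\nabla\bar f)
\end{equation}
for $f\in S^{1,2}_{loc}\cap L^\infty$ and $\eta\in C_c^\infty(0,\infty)$. By duality $\nabla\bar f\in L^2_{loc}$, and so $\bar f\in S^{1,2}_{loc}$, since the origin has zero capacity. By approximation, \eqref{Mean} holds for all compactly supported radial $\eta$ with $\eta\nabla\rho\in L^2$. In particular, $\bar f$ and $f-\bar f$ are orthogonal for the Dirichlet integral when $f$ is a test function.

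\subsection{A Hardy Inequality}

Let $\langle f\rangle$ be the mean of $f$ in the variable $\omega$ alone. Write $f=f_0+f_1+f_2$, where $f_0=\langle f\rangle$, $f_1$ is the projection onto spherical harmonics of degree one in $\omega$, and $f_2$ is the rest. Set
\begin{equation}
D_f(\sigma):=\overline{|f_0|^2+|f_2|^2}+\int_0^{\pi/3}\left|\partial_\phi\frac{\langle|f_1|^2\rangle^{1/2}}{\sqrt{\cos\phi}}\right|^2d\phi .
\end{equation}
Without the condition $\bar f=0$, the following inequality holds with $m^2$ in place of $m^2+2m$ and no remainder; this is due to Garofalo and Lanconelli \cite{GL}. The separation of variables in the proof goes back to Greiner \cite{Greiner}. See \cite{CFKP} for related inequalities.

\begin{proposition}\label{Hardy}
There is $\epsilon_m>0$ such that every $\ell^2$-valued test function $f$ on $\HH^m$ with $\bar f=0$ satisfies
\[
\frac1{\gamma_m}\int_{\HH^m}|\nabla f|^2\ge\int_{\mathbb{R}}e^{2m\sigma}\left((m^2+2m)\overline{|f|^2}+\epsilon_mD_f\right)d\sigma .
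\]
\end{proposition}

\begin{proof}
By density and lower semicontinuity, we may assume that $f$ is smooth, has finitely many components, and is supported away from the origin. With $\Theta=\sum(y_j\partial_{x_j}-x_j\partial_{y_j})$, and with $*$ denoting complex conjugation,
\[
|\nabla f|^2=|\nabla_zf|^2+4|z|^2|f_t|^2+4\operatorname{Re}(f_t^*\,\Theta f).
\]
Expand each component of $f$ in an orthonormal basis of spherical harmonics $\Upsilon(\omega)$ that are eigenfunctions of $\Theta$. If $\Upsilon$ has degree $\ell$, then $\Theta\Upsilon=id\Upsilon$ with $|d|\le\ell$. Different terms are orthogonal for the Dirichlet integral. With $s=|z|^2$, a term $F(s,t)\Upsilon$ contributes the density
\[
4s|F_s|^2+4s\Big|F_t+\frac{id}{2s}F\Big|^2+\frac{\ell(\ell+2m-2)-d^2}{s}|F|^2 .
\]
Put $F=e^{-m\sigma}G(\sigma,\phi)$. By \eqref{Polar}, the energy of this term is
\begin{multline*}
\iint\cos^m\phi\,\Big(m^2|G|^2+|G_\sigma+id\tan\phi\,G|^2+4\big|G_\phi+\tfrac{id}2G\big|^2\\
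+\frac{\ell(\ell+2m-2)-d^2}{\cos^2\phi}|G|^2\Big)\,d\sigma\,d\phi .
\end{multline*}
If $\ell=0$, then $G(\sigma,\cdot)$ has zero mean for $\cos^m\phi\,d\phi$. The first eigenvalue of $\Sp^{m+1}$ is $m+1$, so the energy is at least $(m^2+4m+4)\iint\cos^m\phi\,|G|^2$.

If $\ell\ge1$, write $G=e^{-id\phi/2}(\cos\phi)^{\ell/2}h$. Then $h$ is smooth up to $\phi=\pm\frac\pi2$, because $F$ is $|z|^\ell$ times a smooth function of $(s,t)$. The function $\psi=(\cos\phi)^{\ell/2}$ solves
\[
-4(\psi''-m\tan\phi\,\psi')+\frac{\ell(\ell+2m-2)}{\cos^2\phi}\psi=\ell(\ell+2m)\psi .
\]
Moreover, integrating by parts in $\phi$ and then in $\sigma$,
\[
\iint\cos^{m+\ell}\phi\,\tan\phi\,\operatorname{Im}(h^*h_\sigma)=\frac2{m+\ell}\iint\cos^{m+\ell}\phi\,\operatorname{Im}(h_\phi^*h_\sigma).
\]
Hence the energy equals
\[
\iint\cos^{m+\ell}\phi\,\Big(\big(m^2+\ell(\ell+2m)-d^2\big)|h|^2+|h_\sigma|^2+4|h_\phi|^2+\frac{4d}{m+\ell}\operatorname{Im}(h_\phi^*h_\sigma)\Big).
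\]
Since $|d|\le\ell$, this is at least
\[
(m^2+2m\ell)\iint\cos^m\phi\,|G|^2+\frac{4m}{m+\ell}\iint\cos^{m+\ell}\phi\,|h_\phi|^2 .
\]
Now sum over all terms. The degrees $\ell\ne1$ have constant at least $m^2+4m$, which gives the first part of $D_f$. If $\mathbf h$ is the vector of all the functions $h$ with $\ell=1$, then $|\mathbf h|$ is a constant multiple of $e^{m\sigma}\langle|f_1|^2\rangle^{1/2}/\sqrt{\cos\phi}$. As $|\partial_\phi|\mathbf h||\le|\mathbf h_\phi|$, this gives the second part.
\end{proof}

The remainder controls the oscillation of a map whose length is close to one.

\begin{lemma}\label{Quartic}
Let $u\in S^{1,2}_{loc}(\HH^m,\ell^2)$ with $|u|\le1$, and let $w=u-\bar u$. Then, for a.e. $\sigma$,
\[
(1-|\bar u|^2)^2\le C_m\left(D_w+\overline{1-|u|^2}\right).
\]
\end{lemma}

\begin{proof}
Fix $\sigma$. Put $\delta=1-|\bar u|^2$, $n(\phi)=\langle|w_1|^2\rangle^{1/2}\le1$ and $D=D_w+\overline{1-|u|^2}$. We may assume $D\le1$. From $\langle|u|^2\rangle=|\bar u+w_0|^2+n^2+\langle|w_2|^2\rangle$, and since $|\bar u|\le1$ and $|\bar u+w_0|\le1$, we get
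\[
|\delta-n^2|\le\langle1-|u|^2\rangle+\langle|w_2|^2\rangle+2|w_0|.
\]
Thus $\int_0^{\pi/3}|\delta-n^2|\,d\phi\le CD^{1/2}$. On $[0,\frac\pi3]$ the function $n/\sqrt{\cos\phi}$ is bounded by $\sqrt2$ and has oscillation at most $CD^{1/2}$. Hence $\delta/\cos\phi$ lies within $CD^{1/2}$ of a constant in $L^1(0,\frac\pi3)$. Since $1/\cos\phi$ is not constant, $\delta\le CD^{1/2}$.
\end{proof}

\section{Second Variation Formulas}\label{SecondVariation}

One inequality will cover both stable maps and the solutions of the regularized eigenvalue problem. Let $u\in S^{1,2}_{loc}(M,\ell^2)$ and $V\in L^1_{loc}$ satisfy
\begin{equation}\label{Pair}
-\Delta_bu=Vu,\qquad|u|\le1,\qquad V\ge0 .
\end{equation}
The horizontal fields $j_{ab}:=u_a\nabla u_b-u_b\nabla u_a$ are then divergence free.

\begin{definition}
Let $0<\kappa\le1$. A solution $(u,V)$ of \eqref{Pair} is \textit{$\kappa$-stable} if
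\begin{equation}\label{Stable}
\begin{split}
\kappa\int V\alpha^2\le\int\Big(&|\nabla\alpha|^2+|\nabla c|^2+2\sum_ag(\nabla c_a,\,u_a\nabla\alpha-\kappa\alpha\nabla u_a)\\
&+\frac{1+\kappa}2\sum_{a,b}c_b\,g(\nabla c_a,j_{ab})\Big)
\end{split}
\end{equation}
for all real test functions $\alpha$ and all $\ell^2$-valued test functions $c$.
\end{definition}

The last sum is bounded by $2|c||\nabla c||\nabla u|$. By approximation, it is therefore enough to check \eqref{Stable} when $\alpha$ and $c$ are smooth and $c$ has finitely many components.

\begin{proposition}\label{Variation}
\begin{enumerate}
\item If $(u,V)$ solves \eqref{Pair} and $I_V\ge0$ on all real test functions, then $(u,V)$ is $1$-stable.
\item If $u:M\to\Sp^N$ is a stable subelliptic harmonic map and $N\ge3$, then $(u,|\nabla u|^2)$ is $\kappa$-stable with $\kappa=1-\frac2N$.
\end{enumerate}
\end{proposition}

\begin{proof}
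Let $y$ be a bounded solution of $-\Delta_by=Vy$, and let $\psi,\eta$ be test functions. Testing the equation with $\psi\eta$ gives, for the bilinear form of $I_V$,
\begin{equation}\label{Bilinear}
I_V(\psi y,\eta)=\int g(\nabla\psi,\,y\nabla\eta-\eta\nabla y).
\end{equation}

For (1), this shows that $I_V(\alpha+c\cdot u)$ is the right-hand side of \eqref{Stable} minus the left-hand side, with $\kappa=1$ and with $|\sum u_a\nabla c_a|^2$ in place of the larger quantity $|\nabla c|^2$.

For (2), put $V=|\nabla u|^2$. We may assume that $c$ is $\mathbb{R}^{N+1}$-valued. Let $P$ and $T_a$ be the matrices whose $b$-th columns are $e_b-u_bu$ and $u_ae_b-u_be_a$. All these columns are orthogonal to $u$, so stability gives $I_V(\alpha P+\sum c_aT_a)\ge0$. For the Frobenius product,
\begin{gather*}
P\cdot P=N,\qquad|\nabla P|^2=2V,\qquad P\cdot T_a=Nu_a,\\
P\cdot\nabla T_a=(N-1)\nabla u_a,\qquad T_a\cdot\nabla P=\nabla u_a,\\
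T_a\cdot T_b=(N-1)u_au_b+\delta_{ab},\qquad T_a\cdot\nabla T_b=(N-1)u_a\nabla u_b .
\end{gather*}
The entries of $T_a$ are linear in $u$, so \eqref{Bilinear} applies to them. We obtain
\begin{align*}
I_V(\alpha P)&=\int N|\nabla\alpha|^2-(N-2)V\alpha^2,\\
I_V(c_aT_a,\alpha P)&=\int g\big(\nabla c_a,\,Nu_a\nabla\alpha-(N-2)\alpha\nabla u_a\big),\\
I_V\Big(\sum c_aT_a\Big)&=\int|\nabla c|^2+(N-1)\Big|\sum u_a\nabla c_a\Big|^2+(N-1)\sum c_b\,g(\nabla c_a,j_{ab}).
\end{align*}
Use $|\sum u_a\nabla c_a|\le|\nabla c|$, divide by $N$, and note that $\frac{N-1}N=\frac{1+\kappa}2$.
\end{proof}

\section{Entire Solutions}\label{Entire}

Throughout this section $(u,V)$ is a $\kappa$-stable pair on $\HH^m$, and $w=u-\bar u$.

\begin{proposition}\label{KeyInequality}
Let $\alpha$ be a compactly supported Lipschitz function of $\rho$ that is constant near the origin. Then
\begin{equation}\label{Key}
\begin{split}
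\kappa\int|\nabla(\alpha w)|^2+(1+\kappa)\alpha^2|\nabla\bar u|^2&+V\alpha^2(1-|u|^2)\\
&\le\int\big((1+\kappa)|w|^2+1-|u|^2\big)|\nabla\alpha|^2 ,
\end{split}
\end{equation}
where the factor $\kappa$ multiplies the whole integral on the left.
\end{proposition}

\begin{proof}
Regard $\alpha$ and $\bar u$ as functions of $\rho$, and take
\[
c(\rho)=\kappa\,\alpha(\rho)\bar u(\rho)+(1+\kappa)\int_\rho^\infty\alpha'(r)\,\bar u(r)\,dr .
\]
This is a radial test function, and $\nabla c=-(\bar u\nabla\alpha-\kappa\alpha\nabla\bar u)$. Since $j_{ab}$ is divergence free, its flux through almost every level set of $\rho$ is zero. Hence the last term of \eqref{Stable} integrates to zero. By \eqref{Coarea} and \eqref{Mean}, we may replace $u$ by $\bar u$ in the third term, which then equals $-2|\nabla c|^2$. Therefore
\begin{equation}\label{Key1}
\kappa\int V\alpha^2\le\int|\nabla\alpha|^2-|\bar u\nabla\alpha-\kappa\alpha\nabla\bar u|^2 .
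\end{equation}
On the other hand, testing \eqref{Pair} with $\alpha^2u$ and using the orthogonality of $\alpha w$ and $\alpha\bar u$,
\begin{equation}\label{Key2}
\int V\alpha^2|u|^2=\int|\nabla(\alpha w)|^2+|\bar u\nabla\alpha+\alpha\nabla\bar u|^2-|u|^2|\nabla\alpha|^2 .
\end{equation}
When \eqref{Key2} is inserted in \eqref{Key1}, the mixed terms cancel:
\[
\kappa|\bar u\nabla\alpha+\alpha\nabla\bar u|^2+|\bar u\nabla\alpha-\kappa\alpha\nabla\bar u|^2=(1+\kappa)\big(|\bar u|^2|\nabla\alpha|^2+\kappa\alpha^2|\nabla\bar u|^2\big).
\]
What remains on the right is $\int(1+\kappa|u|^2-(1+\kappa)|\bar u|^2)|\nabla\alpha|^2$. Since $\overline{|u|^2}=|\bar u|^2+\overline{|w|^2}$, this is the right-hand side of \eqref{Key}.
\end{proof}

\begin{proposition}\label{Rigidity}
Let $m\in\{1,2\}$ and $\frac12\le\kappa\le1$, and assume that $V\ge1$ a.e. on $\{|u|<1\}$.
\begin{enumerate}
\item There is an absolute constant $C$ such that
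\[
\liminf_{R\to\infty}R^{2-Q}\int_{\{\rho<R\}}|\nabla u|^2\le C\,(m-2\kappa)_+^{1/2}.
\]
\item If $2\kappa\ge m$, then $u$ is a constant unit vector.
\end{enumerate}
\end{proposition}

\begin{proof}
Define the functions of $\sigma$
\[
\delta_1=\overline{|w|^2},\qquad\delta_2=\overline{1-|u|^2},\qquad\delta=\delta_1+\delta_2=1-|\bar u|^2\le1 .
\]
Take $\alpha=e^{-m\sigma}\chi(\sigma)$ in \eqref{Key}, so that $|\nabla\alpha|^2=\rho^{-Q}|\nabla\rho|^2(\chi'-m\chi)^2$. Apply Proposition \ref{Hardy} to $\alpha w$, and use $V(1-|u|^2)\ge(1-|u|^2)|\nabla\rho|^2$. By \eqref{Coarea}, with primes denoting $\sigma$-derivatives,
\begin{equation}\label{Cylinder}
\begin{split}
\kappa\int\chi^2\Big((m^2+2m)\delta_1+\epsilon_mD_w&+|\bar u'|^2+e^{2\sigma}\delta_2\Big)d\sigma\\
&\le\int(\chi'-m\chi)^2\big((1+\kappa)\delta_1+\delta_2\big)\,d\sigma .
\end{split}
\end{equation}
At points where $\chi=1$, $\chi'=0$ and $\sigma\ge2$, we have $\kappa e^{2\sigma}\ge m^2+1$. There the left integrand minus the right one is at least
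\begin{equation}\label{Plateau}
\tfrac12\epsilon_mD_w+\delta_2-m(m-2\kappa)\delta_1 .
\end{equation}

First let $\chi$ be piecewise linear, equal to $1$ on $[2,L+2]$ and to $0$ outside $[1,L+3]$. The two unit intervals contribute at most a constant to the right-hand side of \eqref{Cylinder}. By \eqref{Plateau} and Lemma \ref{Quartic},
\[
\int_2^{L+2}\delta^2\,d\sigma\le C\int_2^{L+2}(D_w+\delta_2)\,d\sigma\le C+C(m-2\kappa)_+L .
\]
Letting $L\to\infty$, we find
\begin{equation}\label{SmallScale}
\liminf_{T\to\infty}\int_T^{T+1}\delta\,d\sigma\le C(m-2\kappa)_+^{1/2}.
\end{equation}

For (1), use \eqref{Key} with $\alpha=1$ for $\sigma\le T$, $\alpha=0$ for $\sigma\ge T+1$, and $\alpha$ linear in $\sigma$ in between. It gives $\int_{\{\rho<e^T\}}|\nabla u|^2\le Ce^{2mT}\int_T^{T+1}\delta\,d\sigma$, and \eqref{SmallScale} applies.

For (2), fix $S\ge2$ and let $T>S$. Let $\chi=e^{m(\sigma-S)}$ for $\sigma\le S$ and $\chi=1$ on $[S,T]$, and let $\chi$ decrease linearly to zero on $[T,T+1]$. The right integrand in \eqref{Cylinder} vanishes for $\sigma<S$, and \eqref{Plateau} is nonnegative on $[S,T]$. Hence
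\[
\int_{-\infty}^S\chi^2\big(\delta_1+|\bar u'|^2+e^{2\sigma}\delta_2\big)\,d\sigma\le C\int_T^{T+1}\delta\,d\sigma .
\]
By \eqref{SmallScale}, the left-hand side is zero. So $w=0$, $\bar u$ is constant and $|u|=1$ on $\{\sigma<S\}$. As $S$ is arbitrary, the proof is complete.
\end{proof}

\section{Stable Maps: Proof of Theorems \ref{Regularity} and \ref{Liouville}}\label{StableMaps}

Let $u:M\to\Sp^N$ be a stable subelliptic harmonic map with $N\ge4$, and let $\kappa=1-\frac2N$. For $r\le r_0$, set
\[
E(x,r):=r^{2-Q}\int_{B_r(x)}|\nabla u|^2,\qquad O(x,r):=\fint_{B_r(x)}|u-u_{B_r(x)}|^2 .
\]
It is important that the constants in the next two lemmas depend only on $m$, and not on $N$. That stability can take the place of minimality in compactness arguments for sphere-valued maps was observed by Hong and Wang \cite{HongWang}.

\begin{lemma}\label{Caccioppoli}
We have $E(x,r/2)\le C\,O(x,r)$ and $O(x,r)\le C\min\{1,E(x,r)\}$.
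\end{lemma}

\begin{proof}
The second inequality follows from (F1) and $|u|=1$. For the first, let $e$ be a unit vector closest to $u_{B_r(x)}$, so that $|u-e|\le2|u-u_{B_r(x)}|$. Take $c=-\alpha e$ in \eqref{Stable}. The last term vanishes because $j_{ab}=-j_{ba}$. Since $2-2e\cdot u=|u-e|^2$ and $e\cdot\nabla u=(e-u)\cdot\nabla u$, we get
\[
\kappa\int|\nabla u|^2\alpha^2\le\int|u-e|^2|\nabla\alpha|^2+2\kappa|\alpha||\nabla\alpha||u-e||\nabla u| .
\]
Hence $\int|\nabla u|^2\alpha^2\le8\int|u-e|^2|\nabla\alpha|^2$. Now let $\alpha$ be a standard cutoff function.
\end{proof}

\begin{lemma}\label{Epsilon}
There are $\epsilon_0,\tau\in(0,1)$ such that $E(x,r)\le\epsilon_0$ implies $E(x,\tau r)\le\frac12E(x,r)$. If $E(x,r)\le2^{2-Q}\epsilon_0$, then $u$ is smooth near $x$.
\end{lemma}

\begin{proof}
Put $E=E(x,r)$ and $B=B_r(x)$. Write $u=h+\xi$, with $\Delta_bh=0$ and $\xi\in S_0^{1,2}(B)$. Both $h$ and $\xi$ have no more energy than $u$.

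Let $\zeta\in S^{1,2}_0(B)$ solve $-\Delta_b\zeta=\xi/|\xi|$, where the right-hand side is zero on $\{\xi=0\}$. Applying (F2) to $e\cdot\zeta$ for unit vectors $e$ gives $|\zeta|\le Cr^2$. Therefore
\[
\fint_B|\xi|=\fint_B\sum_ag(\nabla\zeta_a,\nabla u_a)=\fint_B|\nabla u|^2\,u\cdot\zeta\le CE .
\]
The Sobolev inequality for $|\xi|$ gives $(\fint_B|\xi|^{2^*})^{1/2^*}\le CE^{1/2}$. Interpolating, $\fint_B|\xi|^2\le CE^{1+\vartheta}$ with $\vartheta=\frac2{Q+2}$. Applying (F1) and (F2) to the components of $h-h_B$ and summing, we get $|\nabla h|^2\le Cr^{-2}E$ on $B_{r/2}(x)$. For $\tau\le\frac14$, Lemma \ref{Caccioppoli} then yields
\[
E(x,\tau r)\le C\,O(x,2\tau r)\le C\big(\tau^2+\tau^{-Q}E^\vartheta\big)E .
\]
Choose first $\tau$ and then $\epsilon_0$ to obtain the decay.

If $E(x,r)\le2^{2-Q}\epsilon_0$, then $E(y,r/2)\le\epsilon_0$ for all $y\in B_{r/2}(x)$. By iteration, $O(y,s)\le C(s/r)^\mu$ for $s\le r/2$ and some $\mu>0$. So $u$ is H\"older continuous near $x$ by Campanato's criterion, and smooth by (F3).
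\end{proof}

\begin{proof}[Proof of Theorem \ref{Regularity}]
Fix $p\in M$, and let $v_j$ be the map $u$ rescaled at $p$ by $r_j\to0$. By Lemma \ref{Caccioppoli}, the energies of the $v_j$ are bounded on compact subsets of $\HH^m$. A subsequence converges to a map $v:\HH^m\to\Sp^N$, weakly in $S^{1,2}_{loc}$ and strongly in $L^2_{loc}$.

The equations $\Div j_{ab}=0$ pass to the limit. Testing them with $\varphi v_a$ and summing over $a$ shows that $v$ solves \eqref{HM}. For smooth $\alpha$ and $c$, the right-hand side of \eqref{Stable} is continuous under this convergence, and the left-hand side is lower semicontinuous. Thus $(v,|\nabla v|^2)$ is $\kappa$-stable.

If $m=1$ and $N\ge4$, then $m-2\kappa\le0$. If $m=2$, then $m-2\kappa=4/N$. Kor\'anyi and Carath\'eodory balls are comparable. So, by Proposition \ref{Rigidity} and (F1), for every $\eta>0$ there is $N_0(\eta)$ such that, under \eqref{Range},
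\[
\fint_{B_R(0)}|v-v_{B_R(0)}|^2<\eta\qquad\text{for some }R>0 .
\]
By $L^2$ convergence, $O(p,r_jR/2)\le C\eta$ for large $j$, and so $E(p,r_jR/4)\le C\eta$ by Lemma \ref{Caccioppoli}. We fix the absolute constant $\eta$ so that $C\eta\le2^{2-Q}\epsilon_0$. By Lemma \ref{Epsilon}, $u$ is smooth near $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Liouville}]
Assume \eqref{Range}, enlarging $N_0$ if necessary. Proposition \ref{Rigidity} gives radii $R_j\to\infty$ with $E(0,R_j)\le\epsilon_0$. Iterating Lemma \ref{Epsilon}, we get $E(0,r)\le C(r/R_j)^\mu\to0$ for each fixed $r$. Hence $u$ is constant.

For the second statement we adapt the Euclidean example of J\"ager and Kaul \cite{JK}. The map $u=z/|z|$ does not depend on $t$, and it solves \eqref{HM} with $V:=|\nabla u|^2=(2m-1)|z|^{-2}$. The horizontal field $|z|^{-2}\sum(x_jX_j+y_jY_j)$ has length $|z|^{-1}$ and divergence $(2m-2)|z|^{-2}$. Integration by parts and the Cauchy--Schwarz inequality therefore give
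\[
\int|\nabla f|^2\ge(m-1)^2\int|z|^{-2}f^2 .
\]
For $m\ge4$ we have $(m-1)^2\ge2m-1$, so $I_V\ge0$. If $v$ is $\Sp^N$-valued and $v-u$ is a test function, then \eqref{HM} and $2u\cdot(v-u)=-|v-u|^2$ give
\[
\int|\nabla v|^2-|\nabla u|^2=I_V(v-u)\ge0 .\qedhere
\]
\end{proof}

\section{The Regularized Problem}\label{Regularized}

From now on $M$ is closed, $k\ge1$ is fixed, and constants may depend on $M$ and $k$. For $K>0$, set
\begin{equation}
\V_k^K:=\sup\left\{\int_MV:\ |V|\le K,\ \ind V\le k\right\}.
\end{equation}
Then $\V_k^K$ increases to $\V_k$ as $K\to\infty$. The separation argument in the next proof is that of Nadirashvili \cite{Nadirashvili} and El Soufi and Ilias \cite{ESI}.

\begin{proposition}\label{Euler}
The supremum $\V_k^K$ is attained by a potential $V_K$. There is a map $u$, with finitely many components and with $u$ and $\nabla u$ continuous, such that $-\Delta_bu=V_Ku$, $|u|\le1$, and
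\begin{equation}\label{EL}
V_K=K\ \text{ a.e. on }\{|u|<1\},\qquad V_K=|\nabla u|^2\ \text{ a.e. on }\{|u|=1\}.
\end{equation}
In particular, $V_K\ge0$.
\end{proposition}

\begin{proof}
If $I_V$ is negative definite on a subspace of dimension $k+1$, then the same holds for all potentials in a weak$^*$ neighborhood of $V$. So the admissible set is weak$^*$ compact, and a maximizer $V=V_K$ exists.

Let $f_1,\dots,f_n$ be a basis of the kernel of $-\Delta_b-V$. Consider directions $h=W-V$ with $|W|\le K$. Suppose that the matrix $(-\int hf_if_l)$ is positive definite, a condition that is void if $n=0$. Then the zero eigenvalues become positive along $V+sh$, so $V+sh$ is admissible for small $s>0$. This forces $\int h\le0$. Thus the convex set of all pairs $(\int h,(-\int hf_if_l))$ misses the open cone of pairs consisting of a positive number and a positive definite matrix.

Separating these two sets gives a number $a\ge0$ and a matrix $\Gamma\ge0$, not both zero, with $\int h\,(a-\sum\Gamma_{il}f_if_l)\le0$ for all $h$. Diagonalizing $\Gamma$, we write $\sum\Gamma_{il}f_if_l=|u|^2$ with $-\Delta_bu=Vu$. Then
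\begin{equation}\label{Separation}
\int_M(W-V)(a-|u|^2)\le0\qquad\text{whenever }|W|\le K .
\end{equation}
If $a=0$, then $u\not\equiv0$, and $W=-K$ gives $\int|\nabla u|^2=\int V|u|^2<0$, which is impossible. So we may scale to $a=1$. By \eqref{Separation}, $V=K$ a.e. on $\{|u|<1\}$ and $V=-K$ a.e. on $\{|u|>1\}$.

The regularity of $u$ follows from (F2), and
\begin{equation}\label{Modulus}
\tfrac12\Delta_b|u|^2=|\nabla u|^2-V|u|^2 .
\end{equation}
The right-hand side is positive on $\{|u|>1\}$. Testing with $(|u|^2-1)_+$ shows that this set is empty. Finally, the horizontal derivatives of a Sobolev function vanish a.e. on each of its level sets. Using this twice, $\Delta_b|u|^2=0$ a.e. on $\{|u|=1\}$, and \eqref{Modulus} gives the second part of \eqref{EL}.
\end{proof}

\section{Uniform Estimates in $K$}\label{Uniform}

The first estimate is in the spirit of Korevaar's bound \cite{Korevaar,GNY}. It shows in particular that $\V_k<\infty$.

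\begin{lemma}\label{Morrey}
If $0\le V\in L^\infty(M)$ and $\ind V\le k$, then $\int_{B_r(x)}V\le Cr^{Q-2}$ for all $x$ and $r$, with $C$ independent of $V$.
\end{lemma}

\begin{proof}
Let $\nu$ be the measure with density $V$, and let $\Lambda=\sup_{x,r}r^{2-Q}\nu(B_r(x))<\infty$. Choose $x$ and $r\le2\operatorname{diam}M$ with $\nu(B_r(x))\ge\frac12\Lambda r^{Q-2}$. Fix $\tau$ with $k(5\tau)^{Q-2}=\frac14$, and cover $B_r(x)$ by at most $C\tau^{-Q}$ balls of radius $\tau r$.

Any $k$ balls of radius $5\tau r$ have total mass at most $\frac14\Lambda r^{Q-2}$. We can therefore select, one at a time, $k+1$ balls of the cover with centers at least $4\tau r$ apart, each of mass at least $C^{-1}\tau^Q\Lambda r^{Q-2}$. Their standard cutoff functions have disjoint supports and energy at most $C(\tau r)^{Q-2}$. Since $\ind V\le k$, the form $I_V$ is nonnegative on one of them. Hence $\Lambda\le C\tau^{-2}$.
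\end{proof}

Next we show that the index cannot concentrate at small scales.

\begin{lemma}\label{LocalStability}
Assume $\V_k>\V_{k-1}$. Let $K_j\to\infty$, $x_j\in M$ and $r_j\to0$, and put $V_j=V_{K_j}$. Then, for large $j$, $I_{V_j}\ge0$ on test functions supported in $B_{r_j}(x_j)$.
\end{lemma}

\begin{proof}
Suppose that, along a subsequence, $I_{V_j}(\varphi_j)<0$ for some $\varphi_j$ supported in $B_{r_j}(x_j)$. Fix $R,\epsilon\in(0,1)$, and set
\[
W_j=(1-\epsilon)V_j\,1_{M\setminus B_R(x_j)}-\epsilon .
\]
We claim that $\ind W_j\le k-1$ for large $j$. Let $\zeta_j$ be the logarithmic cutoff that vanishes on $B_{2r_j}(x_j)$ and equals $1$ outside $B_R(x_j)$. Then $\|\nabla\zeta_j\|_{Q}\to0$. By the H\"older and Sobolev inequalities,
\[
\int|\nabla(\zeta_jf)|^2\le(1+o(1))\int|\nabla f|^2+\epsilon f^2
\]
uniformly in $f$. For large $j$, $I_{W_j}(f)<0$ therefore implies $I_{V_j}(\zeta_jf)<0$. The functions $\zeta_jf$ and $\varphi_j$ have disjoint supports, so $\ind V_j\ge\ind W_j+1$. This proves the claim.

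By Lemma \ref{Morrey}, it follows that
\[
\V_{k-1}\ge\limsup_{j\to\infty}\int_MW_j\ge(1-\epsilon)(\V_k-CR^{Q-2})-\epsilon|M| .
\]
Letting $R,\epsilon\to0$ contradicts $\V_k>\V_{k-1}$.
\end{proof}

\begin{proposition}\label{Bound}
Let $m\in\{1,2\}$, and assume $\V_k>\V_{k-1}$. Then $\|V_K\|_\infty$ is bounded independently of $K$.
\end{proposition}

\begin{proof}
Suppose that $L_j:=\|V_{K_j}\|_\infty\to\infty$, and let $u^j$ be the maps given by Proposition \ref{Euler}. There is a point $x_j$ such that
\begin{equation}\label{Point}
|\nabla u^j(x_j)|^2\ge L_j|u^j(x_j)|^2 .
\end{equation}
Indeed, if $|u^j|\equiv1$, then $V_{K_j}=|\nabla u^j|^2$, and we take a maximum point of this function. Otherwise $L_j=K_j$, and we take a minimum point of $|u^j|$. Near it $V_{K_j}=K_j$ and $u^j$ is smooth, so \eqref{Point} follows from \eqref{Modulus}.

Rescale at $x_j$ by $L_j^{-1/2}$. On domains exhausting $\HH^m$, we obtain maps $v_j$ and potentials $W_j$ that solve \eqref{Pair} for the rescaled operators and satisfy
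\[
0\le W_j\le1,\qquad(1-W_j)(1-|v_j|^2)=0,\qquad|\nabla v_j(0)|\ge|v_j(0)| .
\]
Applying (F2) to $e\cdot v_j$ for unit vectors $e$, we see that $|\nabla v_j|$ is bounded on compact sets, independently of the number of components.

Let $(p_i)$ be a dense sequence in $\HH^m$. After composing $v_j$ with a linear isometry into $\ell^2$, we may assume that $v_j(p_i)\in\operatorname{span}\{e_1,\dots,e_i\}$ whenever $p_i$ is in its domain. Along a subsequence, $v_j(p_i)$ converges for every $i$. By equicontinuity, $v_j\to v$ in $\ell^2$ locally uniformly. We may also assume that $W_j\to W$ weakly$^*$.

The components of $v_j$ converge weakly in $S^{1,2}_{loc}$. Hence $(v,W)$ solves \eqref{Pair} on $\HH^m$, and $W=1$ a.e. on $\{|v|<1\}$. By Lemma \ref{LocalStability}, $I_W\ge0$ on $C_c^\infty(\HH^m)$, and so on all test functions. Thus $(v,W)$ is $1$-stable by Proposition \ref{Variation}, and $v$ is a constant unit vector by Proposition \ref{Rigidity}.

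Now apply (F2) to $e\cdot(v_j-v)$ on $B_r(0)$. It gives $\limsup_j|\nabla v_j(0)|\le Cr$ for every $r>0$. This contradicts $|\nabla v_j(0)|\ge|v_j(0)|\to1$.
\end{proof}

\section{Removing the Constraint: Proof of Theorem \ref{Existence}}\label{Removing}

Let $m\in\{1,2\}$ and $k\ge1$.

\begin{claim}\label{Attained}
There is a smooth nonconstant subelliptic harmonic map $u:M\to\Sp^N$, for some $N$, with $\ind|\nabla u|^2\le k$ and $\int_M|\nabla u|^2=\V_k$.
\end{claim}

\begin{proof}
Testing with constants gives $\V_0=0$, while $\V_1\ge\lambda_1(1)|M|>0$. So the least $k'$ with $\V_{k'}=\V_k$ satisfies $k'\ge1$ and $\V_{k'}>\V_{k'-1}$. A map with the stated properties for $k'$ also has them for $k$. We may thus assume $\V_k>\V_{k-1}$.

By Proposition \ref{Bound}, there is $L$ with $\|V_K\|_\infty\le L$ for all $K$. Then $\V_k^K=\V_k^L$ for all $K\ge L$, so this common value is $\V_k$. Fix $K>L$, and let $u$ be the map from Proposition \ref{Euler}. By \eqref{EL}, the open set $\{|u|<1\}$ is empty and $V_K=|\nabla u|^2$. Hence $u$ is a continuous solution of \eqref{HM} with values in a finite-dimensional sphere. It is smooth by (F3), and nonconstant because $\V_k>0$.
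\end{proof}

\begin{claim}
We have $F_k(\beta)\le\V_k$ for every $\beta$. For the map $u$ of Claim \ref{Attained}, $\lambda_k(|\nabla u|^2)=1$ and $F_k(|\nabla u|^2)=\V_k$.
\end{claim}

\begin{proof}
For bounded $\beta$ and $\lambda\ge0$, we have $\ind(\lambda\beta)\le k$ if and only if $\lambda\le\lambda_k(\beta)$. For general $\beta$, put $\beta_n=\min\{\beta,n\}$. Then $\lambda_k(\beta)\le\lambda_k(\beta_n)$, so $\lambda_k(\beta)\int\beta_n\le\V_k$. Letting $n\to\infty$ proves the first assertion.

Since $\ind|\nabla u|^2\le k$, we have $\lambda_k(|\nabla u|^2)\ge1$. The first assertion and $\int|\nabla u|^2=\V_k$ give the opposite inequality.
\end{proof}

The two claims prove Theorem \ref{Existence}.

\end{document}
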